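\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\vp}{\varphi}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fC}{\mathfrak C}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\wh}{\widehat}
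\newcommand{\wt}{\widetilde}

\title[Local smoothing with $C^{1,1}$ coefficients]{On local smoothing for planar wave equations with $C^{1,1}$ coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the local smoothing conjecture in two space dimensions, for all $2<p<\infty$, for wave equations whose leading coefficients have two bounded derivatives. The result follows from an $L^4$ estimate for a model half-wave evolution. Its proof follows only the $L^2$ mass of a wave in phase space, and replaces the classical biorthogonality by a refined $L^2$ estimate in the manner of Li and Wu.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $a=(a^{jk}(t,x))$ be a real, symmetric, uniformly positive definite matrix on $\R\times\R^2$, and let $b=(b^j(t,x))$ be a vector field. Consider the Cauchy problem
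\begin{equation}\label{wave}
\partial_t^2u=a^{jk}\partial_j\partial_ku+b^j\partial_ju,\qquad u(0)=u_0,\quad \partial_tu(0)=u_1.
\end{equation}
The wave equation of a Riemannian surface has this form in local coordinates. A wave can focus at a given time, and for $p>2$ this costs $\frac12-\frac1p$ derivatives in $L^p$. It cannot stay focused for long, so the loss should be smaller after an integration in time.

\begin{question}
How many derivatives does \eqref{wave} lose in $L^p$ of space-time, and how regular must the coefficients be for the Euclidean answer to persist?
\end{question}

Put $s_p=\max\{0,\frac12-\frac2p\}$. The Euclidean equation loses at least $s_p$ derivatives, and Sogge \cite{So} conjectured that essentially nothing more is lost. We state the conjecture for \eqref{wave}.

\begin{conjecture}\label{conj}
Let $2<p<\infty$, $s>s_p$ and $T>0$. For smooth data supported in a unit disc,
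\begin{equation}\label{LS}
\|u\|_{L^p([0,T]\times\R^2)}\le C\big(\|u_0\|_{W^{s,p}}+\|u_1\|_{W^{s-1,p}}\big).
\end{equation}
\end{conjecture}

The critical exponent is $p=4$. After the work of Mockenhaupt, Seeger and Sogge \cite{MSS}, Wolff \cite{Wo}, and Bourgain and Demeter \cite{BD}, the Euclidean case was settled by Guth, Wang and Zhang \cite{GWZ}. For smooth coefficients, Beltran, Hickman and Sogge \cite{BHS} treated $p\ge6$, and Gao, Liu, Miao and Xi \cite{GLMX} obtained the full range.

For rough coefficients the natural class is $C^{1,1}$. There the rays are unique and wave packets can be constructed \cite{Sm}, while in any lower H\"older class the Strichartz estimates can fail \cite{SS}. Hassell and Rozendaal \cite{HR} proved the sharp fixed-time estimates for planar $C^{1,1}$ coefficients. The closest work to ours is that of Rozendaal and Schippa \cite{RS}. Using bilinear estimates, they recover sharp $L^p\to L^q$ bounds from the smooth theory and deduce a nontrivial gain for $L^p\to L^p$. To our knowledge, the conjectured gain has remained open in this class. We establish it.

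\begin{theorem}\label{main}
Conjecture \ref{conj} holds if $a$ has bounded derivatives of order at most two and $b$ is bounded and Lipschitz. The constant depends only on $p,s,T$, on these bounds, and on the ellipticity of $a$.
\end{theorem}

The condition on $s$ is optimal up to the endpoint. By finite speed of propagation, \eqref{LS} also holds for short times on every compact surface with a $C^{1,1}$ metric.

We derive Theorem \ref{main} from an estimate at one frequency $R$. After dilating by $R$ and discarding the fine oscillation of the coefficients, one is led to a half-wave evolution $U(t,t')$, defined in Section \ref{sec-model}. We measure its data in a norm $N_4$, defined in Section \ref{sec-norm}, which the evolution preserves and which is essentially dominated by the $L^4$ norm.

\begin{theorem}\label{model}
Let $0<\e<10^{-2}$ and $T\ge1$, and let $R$ be large. If $\wh f$ is supported in $\{\frac1{16}\le|\xi|\le16\}$ and $t_*\in[0,TR]$, then
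\[
\|U(\cdot,t_*)f\|_{L^4([0,TR]\times\R^2)}\lesssim R^{\frac14+4\e}N_4(f).
\]
\end{theorem}

\subsection{An $L^2$ approach to an $L^4$ problem}

The proof in \cite{GWZ} has two inputs. One is a Kakeya-type estimate for nonnegative functions. The other is the reverse square function estimate for the parabola \cite{Co}, which rests on locating the Fourier supports of products of waves. Both are used at many scales through Lorentz rescaling, and in \cite{GLMX} this is carried out for a smooth phase function. With $C^{1,1}$ coefficients the rays are only Lipschitz functions of their initial data. We then have neither a smooth phase function nor exact Fourier supports. What survives is the transport of $L^2$ mass along rays.

Our key idea is taken from the work of Li and Wu \cite{LW} on the almost everywhere convergence of Bochner-Riesz means. They prove a refined $L^2$ estimate for broad functions, meaning functions carried by several separated directions. They pass from each scale to the next using only local $L^2$ orthogonality and the fact that transversal tubes cross once. They also observe that this yields the reverse square function estimate, up to $R^\e$, without any information on the Fourier supports of products.

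Their estimate concerns constant coefficients, and we do not apply it as it stands. We use its mechanism, because both of its ingredients remain valid along rough rays. This gives Propositions \ref{broad} and \ref{small}. The alternation of orthogonality and transversality goes back to Bennett, Carbery and Tao \cite{BCT}, and the broad-narrow dichotomy to Bourgain and Guth \cite{BG}.

The surrounding structure is modeled on \cite{GWZ}. Our boxes are phase space versions of their wave envelopes, and the parameter $M$ below replaces their truncation of the cone. The flat case of Proposition \ref{large} is their Kakeya estimate. The wave packets and the geometry of the boxes come from Smith \cite{Sm}.

\subsection{Sketch of the proof of Theorem \ref{model}}

At each scale $r\le R$ we regard $u(t)$ as a distribution of mass over positions and directions. For an angle $\al\ge r^{-1/2}$, a box consists of an arc of length $\al$ and a rectangle of size $\al r\times\max\{\al^2r,M\}$, where $M=R^\e$. Let $\Theta(r)$ be the normalized sum of the squared masses of the boxes, integrated in time and maximized over $\al$. At the smallest scale $\Theta$ controls $\|u\|_4^4$. At the largest scale it is controlled by $N_4(f)^4$.

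We move up by a factor $L^2$, where $L$ is a much smaller power of $R$ than $M$. A large box does not see the interference between wave packets. For such a box the mass moves along rays, and Plancherel's theorem applies with a logarithmic loss.

A small box splits into a narrow part and a broad part. The narrow part passes to the next scale almost for free. The broad part costs a power of $L$ once. After that, the refined $L^2$ estimate carries it up by a factor of at least $M^{1/2}$ with only a constant loss. The power of $L$ is therefore paid so rarely that the total loss is $R^{O(\e)}$.

\bigskip

\noindent{\bf Notation.} We fix $0<\e<10^{-2}$ and $T\ge1$, take $R$ large, and put
\[
A=R^{\e^5},\qquad L=R^{\e^3},\qquad M=R^\e,\qquad I=[0,TR].
\]
Implicit constants, and the constants $C,K,K'$, may depend on $\e,T,s$ and on the bounds for the coefficients, but not on $R$. A quantity is \emph{negligible} if it is $O(R^{-N})$ for every $N$. We write $\cA(\La)=\{\La^{-1}\le|\xi|\le\La\}$ and $D_t=-i\partial_t$, and $q^w$ is the Weyl quantization of $q$.

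\section{Following $L^2$ mass along rough rays}

\subsection{The model evolution}\label{sec-model}

Let $H_0(t,x,\xi)$ be real, and smooth and homogeneous of degree one in $\xi\neq0$. Suppose that its Fourier transform in $x$ is supported in $B(0,R^{-1/2})$. For $|\xi|=1$ and all $n$, assume that
\begin{equation}\label{hyp}
\begin{gathered}
|\partial_x^m\partial_\xi^nH_0|\lesssim R^{-|m|}\quad(|m|\le2),\qquad |\partial_t\partial_\xi^nH_0|\lesssim R^{-1},\\
\ka:=\langle\nabla_\xi^2H_0\,\xi^\perp,\xi^\perp\rangle\sim1.
\end{gathered}
\end{equation}
By Bernstein's inequality, $|\partial_x^m\partial_\xi^nH_0|\lesssim R^{-1-|m|/2}$ when $|m|\ge2$.

Choose a constant $\La\ge32$ such that $|\xi|$ changes by a factor at most $\La$ along a bicharacteristic of $H_0$ in time $TR$. Let $H=\chi(\xi)H_0$, where $\chi\in C_c^\infty(\R^2\setminus0)$ is real and equals $1$ on $\cA(\La^5)$. We denote by $U(t,t')$ the unitary propagator of $D_t+H^w$.

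We use the following result of Koch and Tataru \cite[Section 4]{KT}; see also \cite{Ta}. For $\mathbf z\in T^*\R^2$, let $g_{\mathbf z}$ be the standard Gaussian coherent state centered at $\mathbf z$.

\begin{theorem}\label{KT}
Let $q(\tau,\mathbf z)$ be real and continuous in $\tau$, with $|\partial_{\mathbf z}^mq|\le C_m$ for all $|m|\ge2$. Let $S$ be the propagator of $D_\tau+q^w$, and let $\Psi$ be the Hamilton flow of $q$. For $|\tau-\tau'|\le T$ and every $N$,
\[
|\langle S(\tau,\tau')g_{\mathbf z'},g_{\mathbf z}\rangle|\lesssim_N\big(1+|\mathbf z-\Psi_{\tau,\tau'}\mathbf z'|\big)^{-N}.
\]
\end{theorem}

This applies to $RH$ in the variables $(t/R,\,R^{-1/2}x,\,R^{1/2}\xi)$. In particular, if $\wh f$ is supported in $\cA(16)$, then the part of $U(t,t')f$ with frequencies outside $\cA(\La^2)$ has negligible $L^2$ norm relative to $\|f\|_2$. Also, $U(t,t')f$ has Fourier support in a fixed ball, because $H$ is compactly supported in $\xi$ and band limited in $x$.

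\subsection{Boxes and rays}

Our phase space is $\R^2\times\mathbb S^1$, with points $\ga=(x,e)$. We write $e=(\cos\theta,\sin\theta)$ and $e^\perp=(-\sin\theta,\cos\theta)$. A pair $(\ga_1,\ga_2)$ has relative coordinates
\[
\Om=\theta_2-\theta_1\ (\mathrm{mod}\ 2\pi),\qquad X=x_2-x_1,\qquad Z=e_1\cdot X.
\]
Define the set of pairs
\[
\cB(\al,w,\ell)=\{|\Om|\le\al,\ |X|\le w,\ |Z|\le\ell\},
\]
and let $K\cB$ be obtained by multiplying the three parameters by $K$. We always have $\al\le1$ and $\al w\le\ell\le w$. A \emph{box} of type $\cB$ is a set $\{\ga_2:(\ga_1,\ga_2)\in\cB\}$ with $\ga_1$ fixed. It has measure $\sim\al w\ell$.

Since $\al w\le\ell$, the relation $\cB$ is symmetric and transitive up to constant dilations. A maximal separated set therefore gives a cover $\fC(\cB)$ of phase space by boxes of type $\cB$, whose $K$-dilates have overlap $O_K(1)$. For a finite measure $\mu$ and a set of pairs $\cK$, write $\mu[\cK]=(\mu\times\mu)(\cK)$. By Cauchy-Schwarz, for $K\ge1$,
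\begin{equation}\label{doubling}
\mu[K\cB]\sim_K\sum_{B\in\fC(\cB)}\mu(B)^2.
\end{equation}

The rays solve
\[
\dot x=v(t,x,\theta):=\nabla_\xi H_0(t,x,e),\qquad \dot\theta=-e^\perp\cdot\nabla_xH_0(t,x,e).
\]
Let $\Phi_{t,t'}$ be their flow. Homogeneity gives $e\cdot v=H_0$ and $\partial_\theta v=\ka e^\perp$. The \emph{flat flow frozen at $(t_0,x_0)$} is $(x,e)\mapsto(x+(t-t_0)v_0(\theta),e)$, where $v_0=v(t_0,x_0,\cdot)$. Since $\ka\sim1$,
\begin{equation}\label{speed}
|v_0(\theta_2)-v_0(\theta_1)|\sim|\Om|.
\end{equation}

A single ray drifts far from its flat counterpart. The next lemma says that the relative motion of two nearby rays is nevertheless almost flat.

\begin{lemma}\label{rays}
Let $r\le R$ and $\ell\ge\al^2r$. Suppose that a pair of rays lies in $K\cB(\al,\al r,\ell)$ at time $t_0$.
\begin{enumerate}
\item It lies in $K'\cB(\al,\al r,\ell)$ whenever $|t-t_0|\le Tr$, where $K'=K'(K)$.
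\item Let $|x_1(t_0)-x_0|\lesssim r$. Let $(\Om^0,X^0,Z^0)$ be the relative coordinates of the same initial pair under the flat flow frozen at $(t_0,x_0)$. For $|t-t_0|\le r$ and $\rho=r/R$,
\[
|\Om-\Om^0|\lesssim\rho\al,\qquad|X-X^0|\lesssim\rho\al r,\qquad|Z-Z^0|\lesssim\rho\ell.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{hyp},
\begin{align*}
\dot\Om&=O\big(|\Om|/R+|X|/R^2\big),\\
\dot X&=\int_0^\Om\ka(t,x_1,\theta_1+\phi)\,e^\perp(\theta_1+\phi)\,d\phi+O(|X|/R).
\end{align*}
To compute $\dot Z$, use $e\cdot v=H_0$ to write
\[
e_1\cdot\big(v(t,x_2,\theta_2)-v(t,x_1,\theta_2)\big)=X\cdot\nabla_xH_0(t,x_1,e_1)+O\Big(\frac{|X||\Om|}R+\frac{|X|^2}{R^2}\Big).
\]
The contribution of the component of $X$ along $e_1^\perp$ is cancelled by $\dot e_1\cdot X$. Hence
\[
\dot Z=-\int_0^\Om\ka(t,x_1,\theta_1+\phi)\sin\phi\,d\phi+O\Big(\frac{|Z|}R+\frac{|X||\Om|}R+\frac{|X|^2}{R^2}\Big).
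\]
Gronwall's inequality, applied first to $|\Om|+|X|/r$ and then to $|Z|$, gives (1).

In (2), $\theta_1$ changes by $O(\rho)$ and $\Om$ changes by $O(\rho\al)$. Moreover, $\ka$ differs from its frozen value by $O(\rho)$. The flat flow satisfies the same equations with $\theta_1$, $\Om$ and $\ka$ frozen and with no error terms. Thus $\dot X-\dot X^0=O(\rho\al)$ and $\dot Z-\dot Z^0=O(\rho\al^2+\ell/R)$. Integrating gives (2).
\end{proof}

\subsection{Wave packets and the transport of mass}

Fix a smooth radial function $0\le\beta\le1$ that equals $1$ on $\cA(\La^2)$ and is supported in $\cA(\La^3)$. Fix a real bump function $\psi$ supported in $[-1,1]$ and equal to $1$ near $0$. For $1\le r\le R$, define
\[
\wh\phi_{r,e}(\xi)=c_r\,\beta(\xi)\,\psi\Big(r^{1/2}\Big|\frac\xi{|\xi|}-e\Big|\Big),\qquad \phi^r_{(x,e)}=\phi_{r,e}(\cdot-x),\qquad W_rf(\ga)=\langle f,\phi^r_\ga\rangle.
\]
The constant $c_r\sim r^{1/4}$ is chosen so that $W_r^*W_r=\beta^2(D)$. Then $\|W_r\|\le1$ and
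\begin{equation}\label{decay}
|\phi_{r,e}(x)|\lesssim_N r^{-1/4}\big(1+r^{-1/2}|x|+|x\cdot e|\big)^{-N}.
\end{equation}
For $M^2\le r\le r'\le R$, put
\[
\al_*=\max\{r^{-1/2},A(r')^{-1/2}\},\qquad w_*=A(r')^{1/2},\qquad\cN_{r,r'}=\cB(\al_*,w_*,\al_*w_*).
\]

\begin{lemma}\label{packets}
Let $t,t'\in I$ with $|t-t'|\le Tr'$, and let $k(\ga,\ga')$ be the kernel of $W_rU(t,t')W_{r'}^*$. Then $|k|$, restricted to the set where $(\ga,\Phi_{t,t'}\ga')\notin C\cN_{r,r'}$, is the kernel of an operator of negligible norm on $L^2$.
\end{lemma}

\begin{proof}
Write $(x(t),e(t))=\Phi_{t,t'}\ga'$ and $g=U(t,t')\phi^{r'}_{\ga'}$. We claim two things, each up to a negligible error in $L^2$.
\begin{itemize}
\item $g$ is supported in the $A(r')^{1/2}\times A^2$ rectangle centered at $x(t)$ with short side along $e(t)$.
\item $\wh g$ is supported in the sector of aperture $O(A(r')^{-1/2})$ about $e(t)$.
\end{itemize}
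Together with \eqref{decay}, the claim shows that $k=\langle g,\phi_\ga^r\rangle$ is negligible on the stated set. Theorem \ref{KT}, applied to $RH$ as above, also gives $|k|\lesssim R^{C}(1+|x-x'|/R)^{-6}$. The geometric mean of the two bounds and Schur's test then prove the lemma.

\smallskip

\noindent\textbf{Step 1: A moving frame.} Write $x=x(t)+ye^\perp(t)+ze(t)$, with dual variables $(\xi_y,\xi_z)$, and let $\omega=\xi_y/\xi_z$. In these coordinates the evolution has Weyl symbol $H-\dot x\cdot\xi+\dot\theta(y\xi_z-z\xi_y)$. Where $\chi=1$ and $\xi_z>0$, this equals $\xi_zG$ with
\[
G(y,z,\omega)=H_0\big(t,x(t)+ye^\perp+ze,\,e+\omega e^\perp\big)-\dot x\cdot(e+\omega e^\perp)+\dot\theta\,(y-z\omega).
\]
By homogeneity and the ray equations, $G=G_y=G_\omega=0$ at the origin. Also $G_z=O(R^{-1})$ there. Set
\[
\wt G(Y,Z,\omega)=r'A^{-2}\,G\big(A(r')^{1/2}Y,\ A^2Z,\ A(r')^{-1/2}\omega\big).
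\]
Consider a derivative of $\wt G$ of order $m$ in $(Y,Z)$ and order $n$ in $\omega$, with $m+n\ge2$. By \eqref{hyp} and $A^2\le r'\le R$, it is $O(1)$ if $m\le1$, and it is $O(A^{m-2})$ if $m\ge2$. The value and the gradient of $\wt G$ at the origin are bounded. Hence, on bounded sets, its derivatives of order $j$ are $O(A^{\max\{j-2,0\}})$.

\smallskip

\noindent\textbf{Step 2: Rescaling.} Use the time $\tau=(t-t')/r'$ and the symplectic coordinates
\[
\mathbf z=\big((r')^{-1/2}y,\ A^{-1}z,\ (r')^{1/2}\xi_y,\ A\xi_z\big).
\]
Let $q(\tau,\mathbf z)$ be the symbol of the evolution in these variables. Globally, $q$ is a quadratic polynomial with coefficients $O(R^C)$, plus a symbol all of whose derivatives are $O(R)$. Let
\[
\Sigma_j=\{(0,0,0,\zeta):\La^{-j}\le\zeta\le\La^j\}.
\]
For $\mathbf z/A$ in a fixed small neighborhood of $\Sigma_4$, we have $q(\mathbf z)=A^2\wt q(\mathbf z/A)$, where $\wt q(Y,Z,\eta,\zeta)=\zeta\wt G(Y,Z,\eta/\zeta)$. Multiply $\wt q$ by a fixed cutoff that is supported in this neighborhood and equals $1$ near $\Sigma_4$. Let $q_0$ be the resulting modification of $q$. By Step 1, $q_0$ satisfies the hypothesis of Theorem \ref{KT}. Its Hamilton flow is Lipschitz and maps $A\Sigma_3$ into $A\Sigma_4$.

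\smallskip

\noindent\textbf{Step 3: Comparison.} The coherent state transform of the rescaled initial packet is $O_N(R^C(1+\mathrm{dist}(\mathbf z,A\Sigma_3))^{-N})$, with $C$ independent of $N$. By Theorem \ref{KT}, its evolution $g_0(\tau)$ under $q_0$ satisfies the same bound with $\Sigma_4$ in place of $\Sigma_3$.

The symbol $q-q_0$ vanishes within a distance $\sim A$ of $A\Sigma_4$, and $A$ is a positive power of $R$. So $(q-q_0)^wg_0$ is negligible. By Duhamel's formula and unitarity, $g_0$ differs negligibly from the rescaled $g$. Undoing the scaling proves the claim.
\end{proof}

From now until the end of Section \ref{sec-refined}, fix $f$ and $t_*$ as in Theorem \ref{model}, with $\|f\|_2=1$. Put
\[
u(t)=U(t,t_*)f,\qquad d\mu_r^t=|W_ru(t)|^2\,dx\,de.
\]
We have $u(t)=W_r^*W_ru(t)$ up to a negligible error. In inequalities between masses we omit negligible additive errors.

\begin{lemma}\label{transport}
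Let $t,t'\in I$ with $|t-t'|\le Tr'$, and let $\cK$ be a closed set of pairs. Let $\cK^*$ be the set of pairs obtained from those of $\cK$ by moving each point within a box of type $C\cN_{r,r'}$. Then
\[
\mu_r^t[\cK]\lesssim\big((\Phi_{t,t'})_*\mu_{r'}^{t'}\big)[\cK^*].
\]
\end{lemma}

\begin{proof}
Let $\wt\mu=(\Phi_{t,t'})_*\mu_{r'}^{t'}$. Remove from $W_rU(t,t')W_{r'}^*$ the part of its kernel described in Lemma \ref{packets}. The remaining operator has norm at most $2$. So for $B\in\fC(\cN_{r,r'})$ we have $\mu_r^t(B)\lesssim\wt\mu(CB)+\epsilon_B$, where $\sum_B\epsilon_B$ is negligible. Multiply these inequalities for $B_1$ and $B_2$, and sum over all products $B_1\times B_2$ that meet $\cK$. The boxes $CB$ have bounded overlap, and the lemma follows.
\end{proof}

In passing from $\cK$ to $\cK^*$, the angle $\Om$ changes by $O(\al_*)$, and
\begin{equation}\label{blur}
\cB(\al,w,\ell)^*\subset C\cB\big(\al+\al_*,\ w+w_*,\ \ell+(\al+\al_*)w_*+\al_*w\big).
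\end{equation}
When $r'=L^2r$, we have $\al_*=r^{-1/2}$ and $w_*=ALr^{1/2}$.

\section{Broad pairs and the refined $L^2$ estimates}\label{sec-refined}

\begin{definition}
For $M^2\le r\le R$ and $r^{-1/2}\le\al\le1$, let $\ell_r(\al)=\max\{\al^2r,M\}$ and $\cB_r(\al)=\cB(\al,\al r,\ell_r(\al))$. Define
\[
E_r(\al)=\frac1{\al r\,\ell_r(\al)}\int_I\mu_r^t[\cB_r(\al)]\,dt,\qquad\Theta(r)=\sup_{r^{-1/2}\le\al\le1}E_r(\al).
\]
For $\de^2r\le M$, the \emph{broad pairs} at angle $\de$ and their mass are
\begin{gather*}
\cT_r(\de,K)=K\cB(\de,\de r,M)\cap\{|\Om|\ge\de/K\},\\
\Br_r(\de,K)=\frac1{\de rM}\int_I\mu_r^t[\cT_r(\de,K)]\,dt.
\end{gather*}
\end{definition}

\subsection{The refined estimate for broad pairs}

This is our version of the single-scale estimate of \cite{LW}. The important point is that broad pairs remain broad, so the estimate can be iterated.

\begin{proposition}\label{broad}
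Let $M^2\le r\le R/L^4$ and $AL\le\de r^{1/2}\le M^{1/2}/L$. For each $K$ there is $K'$ such that
\[
\Br_r(\de,K)\lesssim\Br_{L^2r}(\de,K').
\]
\end{proposition}

\begin{proof}
Let $r'=L^2r$, and fix $t_0\in I$. For the pair of scales $(r,r')$, the hypotheses give $\al_*\le\de/(AL)$ and $w_*\le\de r$. By \eqref{blur}, $\cT_r(\de,K)^*\subset\cT_r(\de,K_1)$ for a constant $K_1$. Lemma \ref{transport} then gives, for $t\in I$ with $|t-t_0|\le r'$,
\[
\mu_r^t[\cT_r(\de,K)]\lesssim\mu_{r'}^{t_0}\big[\{(\ga_1,\ga_2):(\Phi_{t,t_0}\ga_1,\Phi_{t,t_0}\ga_2)\in\cT_r(\de,K_1)\}\big].
\]
Take a pair that belongs to the set on the right for some such $t$. We have $\de^2r'\le M$ and $r'/R\le L^{-2}$. So Lemma \ref{rays} applies at scale $r'$ with $\ell=M$, and shows that the pair belongs to $\cT_{r'}(\de,K')$.

The same lemma shows that $|X^0(t)|\lesssim\de r$ at every time $t$ when the pair is counted. By \eqref{speed}, $X^0$ moves along a line with speed $\sim\de$. So these times form a set of measure $O(r)$. Therefore
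\[
\frac1{r'}\int_{I\cap\{|t-t_0|\le r'\}}\frac{\mu_r^t[\cT_r(\de,K)]}{\de rM}\,dt\lesssim\frac{\mu_{r'}^{t_0}[\cT_{r'}(\de,K')]}{\de r'M}.
\]
Integrating over $t_0\in I$ completes the proof.
\end{proof}

\subsection{Small boxes: The broad-narrow analysis}

\begin{proposition}\label{small}
Let $M^2\le r\le R/M^2$ and $r^{-1/2}\le\al\le ALr^{-1/2}$. Then
\[
E_r(\al)\lesssim A^7\,\Theta(L^2r)+L^{13}\sup_{M^{1/2}r\le r''\le R}\Theta(r'').
\]
\end{proposition}

\begin{proof}
Here $\ell_r(\al)=M$. Put $r_1=L^2r$ and $\vartheta=A^2r_1^{-1/2}$.

\smallskip

\noindent\textbf{Step 1: One box.} Fix $t$ and $B\in\fC(\cB_r(\al))$. Let $B^*$ be the concentric box of type $C\cB(\al,Ar_1^{1/2},M)$. By Lemma \ref{packets} with $t'=t$, on $B$ we have
\[
W_ru(t)=W_rW_{r_1}^*\big(\mathbf 1_{B^*}W_{r_1}u(t)\big).
\]
The errors in this identity have negligible total mass when summed over $B$.

Partition the circle into arcs $J$ of length $\sim\vartheta$, and let $m_J=\mu_{r_1}^t(B^*\cap\{e\in J\})$. Only $O(L^2)$ of these numbers are nonzero. Let $J_0$ maximize $m_J$, and let $J_1$ maximize it among the arcs at distance at least $\vartheta$ from $J_0$. Split $W_{r_1}^*(\mathbf 1_{B^*}W_{r_1}u(t))=g_0+g_1$, where $g_0$ comes from the $O(1)$ arcs at distance less than $\vartheta$ from $J_0$. Then
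\[
\|g_0\|_2^2\lesssim m_{J_0},\qquad\|g_1\|_2^2\lesssim L^2m_{J_1}\le L^2(m_{J_0}m_{J_1})^{1/2}.
\]
Let $e_0\in J_0$. For every $e$, the function $W_rg_0(\cdot,e)$ has Fourier support in a strip $|\xi\cdot e_0^\perp|\lesssim\vartheta$. The spatial projection of $B$ has diameter $O(\al r)$. Bernstein's inequality in the direction $e_0^\perp$ therefore gives $\|W_rg_0\|_{L^2(B)}^2\lesssim\al r\vartheta\,\|g_0\|_2^2$. Hence
\begin{equation}\label{bn}
\mu_r^t(B)^2\lesssim(\al r\vartheta)^2m_{J_0}^2+L^4m_{J_0}m_{J_1}.
\end{equation}

\smallskip

\noindent\textbf{Step 2: Summation.} Each point lies in $O(Ar_1^{1/2}/(\al r))$ of the boxes $B^*$. Sum \eqref{bn} over $B$, divide by $\al rM$, and use \eqref{doubling}. We obtain
\begin{equation}\label{bn2}
\frac{\mu_r^t[\cB_r(\al)]}{\al rM}\lesssim\frac{A^5}{r_1^{1/2}M}\,\mu_{r_1}^t[\cB_{r_1}(\vartheta)]+\frac{AL^5}{r^{1/2}M}\,\mu_{r_1}^t[\cK],
\end{equation}
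where $\cK=C\cB(\al,Ar_1^{1/2},M)\cap\{|\Om|\ge\vartheta\}$. The time integral of the first term on the right is $A^7E_{r_1}(\vartheta)$.

Split $\cK$ into $O(\log R)$ pieces on which $|\Om|\sim\de$, with $\vartheta\le\de\lesssim\al$. Let $r_2=L^6r$, so that $A^2L^2\le\de r_2^{1/2}\lesssim AL^4$. Apply Lemma \ref{transport} with $t'=t$ and the scales $(r_1,r_2)$. Now $\al_*=r_1^{-1/2}\le\de/A^2$ and $w_*=Ar_2^{1/2}\le\de r_2$. By \eqref{blur}, each piece is enlarged to a subset of $\cT_{r_2}(\de,K)$ for a constant $K$. Since $\de r_2\lesssim AL^7r^{1/2}$, the time integral of the second term in \eqref{bn2} is
\[
\lesssim L^{13}\max_\de\Br_{r_2}(\de,K).
\]

\smallskip

\noindent\textbf{Step 3: Iteration.} Fix $\de$. Apply Proposition \ref{broad} repeatedly, starting from $r_2$, until the first scale $r''$ with $\de(r'')^{1/2}>M^{1/2}/L$. Every scale at which it is applied is at most $M/(L\de)^2\le Mr\le R/L^4$. There are at most $\e^{-2}$ applications, so the total loss is a constant.

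At the final scale we have $\de^2r''\le M$ and $r''\le R$. Moreover, $r''\gtrsim rM/(A^2L^4)$, so $r''\ge M^{1/2}r$. By \eqref{doubling}, $\Br_{r''}(\de,K')\lesssim E_{r''}(\de)$. This proves the proposition.
\end{proof}

\subsection{Large boxes: A Kakeya-type estimate}

\begin{proposition}\label{large}
Let $M^2\le r\le R/L^4$ and $ALr^{-1/2}\le\al\le1$. Then
\[
E_r(\al)\lesssim(\log R)\,\Theta(L^2r).
\]
\end{proposition}

\begin{proof}
Write $r'=L^2r$, $w=\al r$ and $\ell=\ell_r(\al)$. Fix $t_0\in I$.

\smallskip

\noindent\textbf{Step 1: Reduction to the flat flow.} By \eqref{blur}, $\cB_r(\al)^*\subset C\cB_r(\al)$. So for $|t-t_0|\le r'$, Lemma \ref{transport} bounds $\mu_r^t[\cB_r(\al)]$ by the $\mu_{r'}^{t_0}\times\mu_{r'}^{t_0}$ measure of the pairs that the flow carries into $C\cB_r(\al)$. By Lemma \ref{rays}(1), both points of such a pair lie in one disc of a boundedly overlapping family of discs of radius $Cr'$.

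Freeze the flow at time $t_0$ and at the center of that disc. We have $r'/R\le L^{-2}$ and $\ell_{r'}(\al)\le L^2\ell$. So Lemma \ref{rays}(2) shows that the flat flow carries the pair into $K\cB_r(\al)$ for a constant $K$.

Let $\mu$ be any finite measure on phase space, and let $\mu_t$ be its image under $(x,e)\mapsto(x+tv_0(\theta),e)$. It now suffices to prove
\begin{equation}\label{flat}
\frac1{r'}\int_{-r'}^{r'}\frac{\mu_t[K\cB_r(\al)]}{w\ell}\,dt\lesssim\sum_{\al'}\frac{\mu[\cB_{r'}(\al')]}{\al'r'\ell_{r'}(\al')},
\end{equation}
where $\al'$ runs over the dyadic numbers in $[(r')^{-1/2},1]$. Indeed, we then apply \eqref{flat} to the restriction of $\mu_{r'}^{t_0}$ to each disc, sum over the discs, and integrate in $t_0$.

\smallskip

\noindent\textbf{Step 2: Passing to the Fourier side.} For an arc $J$ with center $e_J$, let $\nu_t^J$ be the spatial projection of the restriction of $\mu_t$ to $\{e\in J\}$. Choose boundedly overlapping arcs $\tau$ of length $\sim\al$ such that any two directions with $|\Om|\le K\al$ lie in a common arc. Put
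\[
\Box_\tau^*=\{k:|k\cdot e_\tau^\perp|\le w^{-1},\ |k\cdot e_\tau|\le\ell^{-1}\}.
\]
Majorize the indicator of a $Cw\times C\ell$ rectangle by a nonnegative function whose Fourier transform is $O(w\ell)$ and is supported in $\Box_\tau^*$. This gives
\begin{equation}\label{fourier}
\frac{\mu_t[K\cB_r(\al)]}{w\ell}\lesssim\sum_\tau\int_{\Box^*_\tau}|\wh{\nu_t^\tau}(k)|^2\,dk.
\end{equation}

\smallskip

\noindent\textbf{Step 3: Orthogonality in time.} Fix $\tau$ and $k\in\Box_\tau^*$. Bisect $\tau$ repeatedly, and stop at an arc $J$ as soon as
\[
|J|\sup_{e\in J}|k\cdot e^\perp|\le1/r'.
\]
On $\tau$ we have $|k\cdot e^\perp|\lesssim1/w$. So the stopping arcs partition $\tau$ and satisfy $|J|\gtrsim\al L^{-2}\ge A(r')^{-1/2}$.

We can write $|k\cdot e^\perp|=|k||\sin(\theta-\theta_k)|$. Its supremum on $J$ is $\gtrsim|k||J|$, so $|k|\lesssim1/(|J|^2r')$. Also $|k\cdot e_J|\lesssim\ell^{-1}+\al w^{-1}\lesssim M^{-1}$. Thus $k\in C\Box_J'^*$, where $\Box_J'^*$ is dual to the rectangle
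\[
\Box_J'=\{X:|X\cdot e_J^\perp|\le|J|r',\ |X\cdot e_J|\le\ell_{r'}(|J|)\}.
\]

Consider $\sigma(\theta)=k\cdot v_0(\theta)$. It satisfies $|\sigma'|\sim|k\cdot e^\perp|$ and has $O(1)$ intervals of monotonicity. The average of $|k\cdot e^\perp|$ over an arc is comparable to its supremum over the parent arc. Hence the total variation of $\sigma$ on each stopping arc $J\ne\tau$ is $\sim1/r'$. It follows that the intervals $\sigma(J)+[-1/r',1/r']$ have bounded overlap.

Let $\eta$ be a Schwartz function with $|\eta|\ge1$ on $[-1,1]$ and with $\wh\eta$ supported in $[-1,1]$. The function $t\mapsto\eta(t/r')\wh{\nu_t^J}(k)$ has spectrum in $-\sigma(J)+[-1/r',1/r']$. By Plancherel's theorem in $t$ and \eqref{fourier}, the left side of \eqref{flat} is
\begin{equation}\label{after}
\lesssim\sum_\tau\sum_J\frac1{r'}\int|\eta(t/r')|^2\int_{C\Box_J'^*}|\wh{\nu_t^J}(k)|^2\,dk\,dt.
\end{equation}
Here $J$ runs over all dyadic subarcs of $\tau$ with $|J|\gtrsim\al L^{-2}$.

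\smallskip

\noindent\textbf{Step 4: Returning to physical space.} Choose a bounded function supported in $\Box_J'$ whose Fourier transform is nonnegative and is $\gtrsim|\Box_J'|$ on $C\Box_J'^*$. It shows that
\[
\int_{C\Box_J'^*}|\wh{\nu_t^J}|^2\,dk\lesssim|\Box_J'|^{-1}(\nu_t^J\times\nu_t^J)\{X\in\Box_J'\}.
\]
For two directions in $J$, the identity $v_0'=\ka e^\perp$ gives $t(v_0(\theta_2)-v_0(\theta_1))\in C(|t|/r')\Box_J'$. By Cauchy-Schwarz,
\begin{align*}
(\nu_t^J\times\nu_t^J)\{X\in\Box_J'\}&\le(\nu_0^J\times\nu_0^J)\{X\in C(1+|t|/r')\Box_J'\}\\
&\lesssim(1+|t|/r')^2\,(\nu_0^J\times\nu_0^J)\{X\in\Box_J'\}.
\end{align*}
The decay of $\eta$ absorbs the first factor. The pairs counted on the right lie in $C\cB_{r'}(\al')$, where $\al'\sim|J|$. For each length the arcs $J$ have bounded overlap. So \eqref{after} and \eqref{doubling} give \eqref{flat}.
\end{proof}

\section{Estimating the model evolution: An invariant norm}

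\subsection{The norm $N_p$}\label{sec-norm}

Let $\al_0=AR^{-1/2}$ and $\cQ_\al=\cB(\al,\al R,\al^2R)$. Note that $\cN_{R,R}=\cQ_{\al_0}$.

\begin{definition}
For $2\le p\le\infty$, let
\begin{gather*}
\|f\|_{p,\al}=(\al^3R^2)^{\frac1p-\frac12}\Big\|\big(\|W_Rf\|_{L^2(B)}\big)_{B\in\fC(\cQ_\al)}\Big\|_{\ell^p},\\
N_p(f)=\sup_{\al_0\le\al\le1}\|f\|_{p,\al}+R^{-10}\|f\|_2.
\end{gather*}
\end{definition}

The last term is there to absorb negligible errors. Let $\cS$ be the class of symbols satisfying $|\partial_x^m\partial_\xi^nq|\lesssim_{m,n}R^{-|m|/2}$ for all $m,n$.

\begin{lemma}\label{norm}
Suppose that $\wh f$ is supported in $\cA(16)$.
\begin{enumerate}
\item $N_p(f)\lesssim\|f\|_2$ and $N_p(f)\lesssim\|f\|_p+R^{-10}\|f\|_2$.
\item $\|f\|_\infty\lesssim AR^{1/2}N_\infty(f)$.
\item $N_p(U(t,t')f)\lesssim N_p(f)$ for $t,t'\in I$.
\item $N_p(q^wf)\lesssim N_p(f)$ for $q\in\cS$.
\item If $\wh c$ is supported in $B(0,\nu)$ with $R^{-1/2}\le\nu\le\frac1{16}$, then
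\[
N_p(cf)\lesssim(\nu R^{1/2})^{3/2}\|c\|_\infty N_p(f).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first bound follows from $\ell^2\subset\ell^p$. For the second, we show that $\|f\|_{p,\al}\lesssim\|f\|_p$ for every $f$. By interpolation it is enough to treat $p=\infty$.

On a box $B\in\fC(\cQ_\al)$, the function $W_Rf$ does not change if we apply to $f$ a smooth cutoff to a sector of aperture $C\al$ in a fixed annulus. This cutoff is bounded on $L^\infty$. By \eqref{decay}, we may then restrict the resulting function to a rectangle of area $O(\al^3R^2)$, with negligible error. Since $\|W_R\|\le1$, we get $\|W_Rf\|^2_{L^2(B)}\lesssim\al^3R^2\|f\|_\infty^2$.

(2) Write $f(x)=\int W_Rf(\ga)\phi_\ga^R(x)\,d\ga$. By \eqref{decay}, all but $O(\al_0^{-1})$ boxes of $\fC(\cQ_{\al_0})$ together contribute a negligible multiple of $\|f\|_2$. On each box, $\int_B|\phi_\ga^R(x)|^2\,d\ga\lesssim\al_0$. Hence
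\[
|f(x)|\lesssim\al_0^{-1}\al_0^{1/2}(\al_0^3R^2)^{1/2}N_\infty(f)=AR^{1/2}N_\infty(f).
\]

(3)--(5) Let $S$ be an operator with $\|S\|\lesssim1$ on $L^2$, and let $\Phi$ be the identity or $\Phi_{t,t'}$. Suppose that, up to an operator of negligible norm, the kernel of $W_RSW_R^*$ is supported where $(\ga,\Phi\ga')\in C\cQ_{\al_1}$, for some $\al_1\ge\al_0$.

Let $\al\ge\al_1$ and $B\in\fC(\cQ_\al)$. Up to negligible errors, $\|W_RSf\|_{L^2(B)}\lesssim\|W_Rf\|_{L^2(\Phi^{-1}(CB))}$. By Lemma \ref{rays}(1), each set $\Phi^{-1}(CB)$ meets $O(1)$ boxes of $\fC(\cQ_\al)$, and each box meets $O(1)$ of these sets. So $\|Sf\|_{p,\al}\lesssim N_p(f)$.

For $\al<\al_1$, group the small boxes into large ones and use $\ell^2\subset\ell^p$. This gives $\|Sf\|_{p,\al}\lesssim(\al_1/\al)^{3/2}\|Sf\|_{p,\al_1}$. Altogether,
\begin{equation}\label{local}
N_p(Sf)\lesssim(\al_1/\al_0)^{3/2}N_p(f).
\end{equation}

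For $S=U(t,t')$, Lemma \ref{packets} allows $\al_1=\al_0$. An operator $q^w$ with $q\in\cS$ is bounded on $L^2$. Up to negligible errors, it moves supports by at most $A$ and frequencies by at most $AR^{-1/2}$. By \eqref{decay} we may again take $\al_1=\al_0$. Finally, multiplication by $c/\|c\|_\infty$ preserves supports and moves frequencies by at most $\nu$. So we may take $\al_1=\max\{\al_0,\nu\}$.
\end{proof}

The same argument compares the norms attached to two parameters $R'\sim R$. After the dilation by $R'/R$, the two families of boxes agree up to constants, and the two families of packets have the same size and decay. So the proof of \eqref{local} applies to the identity operator, with one family of packets on each side. It shows that the norm $N_p$ with parameter $R$ of a function is controlled by the norm with parameter $R'$ of its dilate, whenever that dilate has Fourier support in $\cA(2)$.

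\subsection{Proof of Theorem \ref{model}}

Normalize $\|f\|_2=1$, and put $\mathcal Z=R\,N_4(f)^4$. Since $\mathcal Z\ge R^{-39}$, negligible errors are much smaller than $\mathcal Z$.

First let $R/M^2\le r\le R$. Given $\al$, put $\al'=\min\{1,M\al\}\ge\al_0$. Both $\cB_r(\al)$ and $\cN_{r,R}$ are contained in $\cQ_{\al'}$, and $(\al')^3R^2\le M^7\al r\,\ell_r(\al)$. Lemma \ref{transport} with $t'=t$, \eqref{doubling} and Lemma \ref{norm}(3) give
\begin{equation}\label{top}
\Theta(r)\lesssim M^7\int_IN_4(u(t))^4\,dt\lesssim M^7\mathcal Z.
\end{equation}

Next let $M^2\le r\le R/M^2$. Propositions \ref{small} and \ref{large} give
\begin{equation}\label{recursion}
\Theta(r)\le CA^7\,\Theta(L^2r)+CL^{13}\sup_{M^{1/2}r\le r''\le R}\Theta(r'')+\mathcal Z.
\end{equation}
We have $7\e^5<2\e^4$ and $13\e^3<\e^2/2$. So for large $R$,
\[
CA^7L^{-2\e}+CL^{13}M^{-\e/2}\le\tfrac12.
\]
By downward induction on $r$, \eqref{top} and \eqref{recursion} imply
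\begin{equation}\label{theta}
\Theta(r)\lesssim M^7(R/r)^\e\mathcal Z,\qquad M^2\le r\le R.
\end{equation}

Finally take $r=M^2$. Recall that $u(t)$ has Fourier support in a fixed ball. By Bernstein's inequality, $u(t)=W_r^*W_ru(t)$ up to a negligible error in $L^4$. By \eqref{decay} and Cauchy-Schwarz,
\[
|u(t,x)|\lesssim\mu_r^t\{(x',e):|x'-x|\le M^2\}^{1/2},
\]
again up to a negligible error in $L^4$. Thus $\|u(t)\|_4^4\lesssim M^4\mu_r^t[\{|X|\le2M^2\}]$. Since $\cB_r(1)=\cB(1,M^2,M^2)$, \eqref{doubling} and \eqref{theta} give
\[
\int_I\|u(t)\|_4^4\,dt\lesssim M^8E_r(1)+\mathcal Z\lesssim R^{16\e}\mathcal Z.
\]
This is the assertion of the theorem. \qed

\section{Restoring the rough coefficients and completing the proof}

From now on $u$ solves \eqref{wave} with smooth, compactly supported data. Let $P_\lambda=\vp(D/\lambda)$, for dyadic $\lambda\ge2$, be Littlewood-Paley projections with $\vp$ supported in $\cA(2)$. Let $P_1$ collect the low frequencies. For $0<s<1$, put
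\[
\cD=\cD_{s,p}=\|u_0\|_{H^s}+\|u_1\|_{H^{s-1}}+\sup_\lambda\big(\lambda^s\|P_\lambda u_0\|_p+\lambda^{s-1}\|P_\lambda u_1\|_p\big).
\]
The classical energy inequality holds in $H^1\times L^2$ for \eqref{wave} and for its adjoint. By duality and interpolation,
\begin{equation}\label{energy}
\|u(t)\|_{H^s}+\|\partial_tu(t)\|_{H^{s-1}}\lesssim\cD,\qquad0\le t\le T.
\end{equation}

\subsection{Reduction to the model evolution}

Fix a large dyadic $R$. Let $\mathbf u,\mathbf a,\mathbf b$ be the functions $u,a,b$ evaluated at $(t/R,x/R)$, so that
\[
\partial_t^2\mathbf u=\mathbf a^{jk}\partial_j\partial_k\mathbf u+R^{-1}\mathbf b^j\partial_j\mathbf u.
\]
A subscript $\le\nu$ denotes the smooth truncation to frequencies at most $\nu$ in $x$. Define
\[
H_0=\big((\mathbf a^{jk}\xi_j\xi_k)^{1/2}\big)_{\le R^{-1/2}}.
\]
On $|\xi|=1$, the truncation changes the symbol and each of its $\xi$-derivatives by $O(R^{-1})$. So \eqref{hyp} holds, and $H_0\sim|\xi|$.

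Let $\wt\vp=\sum_{|j|\le2}\vp(2^j\cdot)$. It equals $1$ on $\cA(4)$ and is supported in $\cA(8)$. Put
\[
h=\vp(D)\mathbf u,\qquad\wt h=\wt\vp(D)\mathbf u,\qquad h_\pm=(D_t\mp H^w)h,\qquad G_\pm=(D_t\pm H^w)h_\pm.
\]
The functions $h_\pm$ and $G_\pm$ have Fourier support in $\cA(4)$.

\begin{lemma}\label{reduction}
At each time in $I$,
\begin{gather}
N_p(G_\pm)\lesssim R^{-1}N_p(\wt h)+R^{-1-s}\cD,\label{G}\\
N_p(h)+N_p(\partial_th)\sim N_p(h_+)+N_p(h_-),\qquad\|h\|_4\lesssim\|h_+\|_4+\|h_-\|_4.\label{recover}
\end{gather}
\end{lemma}

\begin{proof}
We use the first-order Weyl calculus: if $q_1,q_2\in\cS$ and $\nabla_xq_1,\nabla_xq_2\in R^{-1}\cS$, then $q_1^wq_2^w-(q_1q_2)^w$ has its symbol in $R^{-1}\cS$. We have
\[
G_\pm=-\partial_t^2h-(H^w)^2h\mp(D_tH)^wh,\qquad D_tH\in R^{-1}\cS.
\]
The last term is controlled by Lemma \ref{norm}(4). In the equation for $\partial_t^2h$, we split the coefficients into three ranges of frequency.

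\emph{Frequencies up to $R^{-1/2}$.} On the support of $\vp$, the symbol $H^2-\mathbf a^{jk}_{\le R^{-1/2}}\xi_j\xi_k$ and its $\xi$-derivatives are $O(R^{-1})$. This symbol is band limited in $x$ at scale $R^{-1/2}$. Hence the operator
\[
\vp(D)\big(\mathbf a^{jk}_{\le R^{-1/2}}\partial_j\partial_k+R^{-1}\mathbf b^j_{\le R^{-1/2}}\partial_j\big)+(H^w)^2\vp(D)
\]
has its symbol in $R^{-1}\cS$. It acts only on $\wt h$, and Lemma \ref{norm}(4) applies.

\emph{Frequencies between $R^{-1/2}$ and $\frac1{16}$.} Here too we may replace $\mathbf u$ by $\wt h$. The dyadic pieces of $\mathbf a$ and of $R^{-1}\mathbf b$ at frequency $\nu$ are $O((R\nu)^{-2})$. By Lemma \ref{norm}(4) and (5), their total contribution is
\[
\lesssim\sum_{\nu\ge R^{-1/2}}(R\nu)^{-2}(\nu R^{1/2})^{3/2}N_p(\wt h)\lesssim R^{-1}N_p(\wt h).
\]

\emph{Higher frequencies.} Return to the original variables, and let $a',b'$ be these parts of the coefficients. When $\lambda\gg R$, only frequencies $\gtrsim\lambda$ of the coefficients can move $P_\lambda u$ to frequency $R$. Therefore, by \eqref{energy},
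\[
\|P_R(a'^{jk}\partial_j\partial_ku+b'^j\partial_ju)\|_2\lesssim\sum_\lambda\frac{\lambda}{\max\{R,\lambda\}}\|P_\lambda u\|_2\lesssim R^{-s}\cD.
\]
After the dilation, the $L^2$ norm of this contribution is $O(R^{-1-s}\cD)$. Lemma \ref{norm}(1) completes the proof of \eqref{G}.

For \eqref{recover}, note that $2D_th=h_++h_-$ and $2H^wh=h_--h_+$. With $Q=\wt\vp/H$, the calculus gives
\[
h=\tfrac12\wt\vp(D)Q^w(h_--h_+)+R^{-1}\wt\vp(D)q^wh
\]
for some $q\in\cS$. The operators on the right are bounded for $N_p$ by Lemma \ref{norm}(4). They are also bounded on $L^4$, because their kernels are $O((1+|x-y|)^{-3})$. The last term can be absorbed, and \eqref{recover} follows.
\end{proof}

\subsection{Propagation of the norm $N_p$}

For dyadic $R\ge2$ and $0\le t\le T$, let
\[
n_R(t)=R^{s-\frac2p}\big(N_p(h(Rt))+N_p(\partial_th(Rt))\big),
\]
where $h$ and $N_p$ are formed with the parameter $R$.

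\begin{proposition}\label{propagate}
For $2\le p\le\infty$ and $0<s<1$, we have $n_R(t)\lesssim\cD$ uniformly in $R$ and $t$.
\end{proposition}

\begin{proof}
Lemma \ref{norm}(1) and \eqref{energy} give $n_R(0)\lesssim\cD$, as well as the crude bound $n_R(t)\lesssim R\cD$. This settles bounded $R$.

Let $R$ be large. The results for $D_t+H^w$ also hold for $D_t-H^w$, by reversing time. The comparison of norms after Lemma \ref{norm} gives
\begin{equation}\label{neighbors}
R^{s-\frac2p}N_p(\wt h(Rt))\lesssim\sum_{R/4\le R'\le4R}n_{R'}(t).
\end{equation}
By Duhamel's formula for $h_\pm$, Lemma \ref{norm}(3) and Lemma \ref{reduction},
\[
n_R(t)\le C\cD+C\int_0^t\sum_{R/4\le R'\le4R}n_{R'}(t')\,dt'.
\]
Iterate this inequality $k$ times, and use the crude bound in the last term. That term is at most $C(20CT)^kR\cD/k!$, which tends to zero. The remaining terms sum to $O(\cD)$.
\end{proof}

\subsection{Completing the proof of Theorem \ref{main}}

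We may assume $T\ge1$. Take $p=4$. Apply Theorem \ref{model} to each term of Duhamel's formula for $h_\pm$, and use Minkowski's inequality. By Lemma \ref{reduction}, \eqref{neighbors} and Proposition \ref{propagate},
\[
\|h\|_{L^4(I\times\R^2)}\lesssim R^{\frac14+4\e}\sum_\pm\Big(N_4(h_\pm(0))+\int_IN_4(G_\pm)\,dt\Big)\lesssim R^{\frac34+4\e-s}\cD_{s,4}.
\]
In the original variables this reads $\|P_Ru\|_{L^4([0,T]\times\R^2)}\lesssim R^{4\e-s}\cD_{s,4}$.

For $p=\infty$, Lemma \ref{norm}(2) and Proposition \ref{propagate} give $\|P_Ru\|_\infty\lesssim AR^{\frac12-s}\cD_{s,\infty}$. Bounded frequencies, and the case $p=2$, follow from \eqref{energy} and Bernstein's inequality. Choose $\e$ small in terms of $s$, and sum over $R$. We obtain
\begin{equation}\label{three}
\|u\|_{L^p([0,T]\times\R^2)}\lesssim\cD_{s,p},\qquad p\in\{2,4,\infty\},\quad s_p<s<1.
\end{equation}

Let $\zeta\in C_c^\infty$ equal $1$ on the unit disc that contains the data. For dyadic $\lambda$, consider the linear map that sends $(f_0,f_1)$ to the solution with data $(\zeta P_\lambda f_0,\lambda\zeta P_\lambda f_1)$. For these data, $\cD_{s,p}\lesssim\lambda^s(\|f_0\|_p+\|f_1\|_p)$.

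The exponent $s_p$ is affine in $1/p$ for $2\le p\le4$ and for $4\le p\le\infty$. So by \eqref{three} and the Riesz-Thorin theorem, this map has norm $O(\lambda^{s'})$ from $L^p\times L^p$ to $L^p([0,T]\times\R^2)$ for every $2\le p\le\infty$ and every $s'>s_p$. Finally, write $u_j=\sum_\lambda\zeta P_\lambda u_j$ for $j=0,1$, choose $s_p<s'<s$, and sum over $\lambda$. This proves \eqref{LS}. \qed

\section{Ending remark: What is left open}

The second derivatives of $a$ enter the proof in three places. They give the relative motion of rays in Lemma \ref{rays}, the coherence of wave packets in Lemma \ref{packets}, and the summability of the rough remainder in Lemma \ref{reduction}. We make no claim for coefficients of lower regularity, and the argument does not reach the endpoint $s=s_p$.

The proof is also specific to the plane. There the critical exponent is $4$, so pairs of rays carry all the information we need. In higher dimensions the critical exponent is below $4$, and counting pairs no longer suffices.

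\end{document}
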